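\documentclass{amsart}

\title[Increasing Unions of Fatou-Bieberbach Domains]{Increasing Unions of Fatou-Bieberbach Domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}

\theoremstyle{definition}
\newtheorem{defin}{Definition}

\newcommand{\NN}{\mathbb{N}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\id}{\mathrm{id}}

\begin{document}

\begin{abstract}
We show that for every $k\geq 3$ there is an increasing sequence of
Fatou-Bieberbach domains in $\CC^k$ whose union is not biholomorphic
to $\CC^k$. The union is a pseudoconvex Runge domain, so a Stein long
$\CC^k$ need not be $\CC^k$. In fact the union contains no Runge
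Fatou-Bieberbach domain. We also construct a continuum of pairwise
non-biholomorphic unions of this kind, none of which has an
automorphism other than the identity.
\end{abstract}

\maketitle

\section{Introduction}

The starting point of this paper is Proposition 3 in [13]: an
increasing union of Runge Fatou-Bieberbach domains in $\CC^k$ is
biholomorphic to $\CC^k$. We show that the Runge hypothesis cannot be
removed when $k\geq 3$. The plan is the following. Section 2 contains
definitions, and Section 3 some facts about polynomial convexity. In
Section 4 we construct Fatou-Bieberbach maps that create new
polynomial hulls, but only thin ones. In Section 5 we use these maps to
build barriers that Runge embeddings cannot cross. Section 6 contains
the proof of the main result:

\begin{theorem}
For every $k\geq 3$ there is an increasing sequence of
Fatou-Bieberbach domains $\Omega_j\subset\CC^k$ whose union $\Omega$
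satisfies the following:

(i) $\Omega$ is a pseudoconvex Runge domain.

(ii) For every compact set $Z\subset\Omega$ with nonempty interior and
every $0<r<1$ there is a compact set $A\subset\Omega$ with this
property: if $F\colon B\rightarrow\Omega$ is a Runge embedding of the
unit ball and $Z\subset F(B_r)$, then $F(B_r)\subset A$.

(iii) No Runge domain contained in $\Omega$ is biholomorphic to
$\CC^k$. In particular, $\Omega$ is not biholomorphic to $\CC^k$.
\end{theorem}

A complex manifold which is an increasing union of copies of $\CC^k$
is called a long $\CC^k$. The result in [13] was a partial answer to a
question of Forn\ae ss and Sibony [6] about such unions. Wold later
found a Fatou-Bieberbach domain that is not Runge [14], and used it to
construct a long $\CC^2$ that is not Stein [15]. Boc Thaler and
Forstneri\v c constructed a continuum of long $\CC^k$'s without
nonconstant holomorphic functions [4]. These examples are distinguished
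from $\CC^k$ by hulls that are not compact. This cannot happen in a
Stein manifold, and every increasing union of Fatou-Bieberbach domains
is Stein by the Behnke-Stein theorem. Whether a Stein long $\CC^k$ can
be different from $\CC^k$ is Problem (C) in the introduction of [4],
and Problem 7.4(b) in the survey [7] by Forstneri\v c and Kutzschebauch.
Theorem 1 shows that it can.

Theorem 1 also says something about single domains. The basin of an
attracting fixed point of an automorphism is Runge and biholomorphic to
$\CC^k$ [11]. By the theorem of Bera and Verma [3], the same holds for
the basin of a uniformly attracting sequence of automorphisms. Taking
any of the domains $\Omega_j$ we get:

\begin{corollary}
For every $k\geq 3$ there is a Fatou-Bieberbach domain in $\CC^k$ that
contains no Runge Fatou-Bieberbach domain. In particular it contains no
basin of a uniformly attracting sequence of automorphisms.
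\end{corollary}

In Section 7 we show that there are many unions as in Theorem 1, and
that they can be rigid:

\begin{theorem}
For every $k\geq 3$ there is a family of domains
$\Omega^a\subset\CC^k$, $a\in\{0,1\}^\NN$, each as in Theorem 1, with
the following property. If $F\colon\Omega^a\rightarrow\Omega^b$ is
biholomorphic, then $a=b$ and $F$ is the identity.
\end{theorem}

Every long $\CC^k$ is an Oka manifold diffeomorphic to $\RR^{2k}$, see
[4]. So the domains $\Omega^a$ form a continuum of Stein Oka structures
on $\RR^{2k}$ with trivial automorphism group. Exotic Stein Oka
structures were recently found among affine algebraic varieties, where
they are detected by symplectic homology [1], [9]. Our domains are
detected by property (ii), which says that they are hyperbolic with
respect to Runge embeddings of the ball.

The proofs use several earlier ideas. We use Wold's domain from [14]
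as a black box. Making the hulls of finitely many small balls escape,
while a polynomially convex set is kept almost fixed, is the method of
[4]. The choice of these balls by compactness, and the downward
induction in Section 6, are modelled on the unavoidable sets of Rosay
and Rudin [11]. The new point is an upper bound for the hulls that are
created. We apply Wold's map in two of the variables and twist a third,
and this forces the new part of the hull towards a hypersurface (Lemma
3). The test functions used there resemble those in Lemma 2 of [13].

The third variable is essential for our method, and the case $k=2$
remains open.

\section{Definitions and Notation}

We let $B_r$ denote the open ball in $\CC^k$ with center at the origin
and radius $r$, and we write $B=B_1$. The polynomial hull of a compact
set $E$ is denoted $\widehat E$. From now on $k\geq 3$. A
Fatou-Bieberbach domain is a proper subdomain of $\CC^k$ that is
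biholomorphic to $\CC^k$.

For holomorphic maps $h_n$ defined on open sets, we write
$h_n\rightarrow h$ on $V$ if every compact subset of $V$ lies in the
domain of $h_n$ for large $n$, and the convergence is uniform on
compact subsets of $V$.

\begin{defin}
An open set $V\subset\CC^k$ is \emph{Runge} if $\widehat E\subset V$
for every compact set $E\subset V$. Equivalently, $V$ is pseudoconvex
and the polynomials are dense in $\cO(V)$. A \emph{Runge embedding} is
an injective holomorphic map $f\colon V\rightarrow\CC^k$ such that both
$V$ and $f(V)$ are Runge.
\end{defin}

Note that $f(V)$ is required to be Runge in $\CC^k$, also when we speak
of a Runge embedding into some subset of $\CC^k$.

\begin{defin}
Let $L\subset\CC^k$ be compact and polynomially convex. An injective
holomorphic map $\Phi\colon\CC^k\rightarrow\CC^k$ is \emph{approximable
near} $L$ if it is a uniform limit of automorphisms of $\CC^k$ on some
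neighborhood of $L$.
\end{defin}

\section{Polynomial Convexity}

We will use the following standard facts, see [10] and [12].

\medskip

(A) If $V$ is Runge, $E\subset V$ is compact and $f\colon
V\rightarrow\CC^k$ is holomorphic, then $f(\widehat
E)\subset\widehat{f(E)}$. Equality holds if $f$ is a Runge embedding.
Hence compositions of Runge embeddings, and restrictions of Runge
embeddings to Runge open subsets, are Runge embeddings.

\medskip

(B) Let $h_n\rightarrow h$ on an open set $V\subset\CC^k$, where the
$h_n$ are injective holomorphic maps into $\CC^k$. If $V$ is connected
and $h(V)$ has an interior point, then $h$ is injective (Hurwitz). If
$h$ is injective, then $h_n^{-1}\rightarrow h^{-1}$ on $h(V)$. In this
case there is, for each compact set $Y\subset h(V)$, a compact set
$E\subset V$ such that $Y\subset h_n(E)$ for all large $n$.

\medskip

(C) Let $L$ be compact and polynomially convex. Then $L$ has a basis of
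Runge neighborhoods. The union of $L$ and a closed ball $P$ is
polynomially convex if $P$ is a sufficiently small ball about a given
point outside $L$. The same holds if $L$ is contained in a closed ball
disjoint from $P$.

\begin{lemma}
Let $f_n\colon V\rightarrow\CC^k$ be Runge embeddings and let
$\Phi_n\colon\CC^k\rightarrow\CC^k$ be injective holomorphic maps. If
$\Phi_n^{-1}\circ f_n\rightarrow f$ on $V$ and $f$ is injective, then
$f$ is a Runge embedding.
\end{lemma}

\begin{proof}
Write $h_n=\Phi_n^{-1}\circ f_n$, and let $Y\subset f(V)$ be compact.
By (B) there is a compact set $E\subset V$ with $Y\subset h_n(E)$ for
large $n$. For large $n$ the map $h_n$ is also defined on $\widehat E$,
and $h_n(\widehat E)\subset f(V)$. By (A),
$$
\Phi_n(\widehat Y)\subset\widehat{\Phi_n(Y)}\subset\widehat{f_n(E)}
=f_n(\widehat E)=\Phi_n(h_n(\widehat E)).
$$
Since $\Phi_n$ is injective, $\widehat Y\subset h_n(\widehat E)\subset
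f(V)$.
\end{proof}

We note two special cases. An injective limit of Runge embeddings is a
Runge embedding. Also, if $\Phi\colon\CC^k\rightarrow\CC^k$ is
injective and holomorphic and $f$ is a Runge embedding into
$\Phi(\CC^k)$, then $\Phi^{-1}\circ f$ is a Runge embedding.

\begin{lemma}
Let $\Phi$ be approximable near $L$.

(a) $\Phi$ restricts to a Runge embedding of a neighborhood of $L$, and
$\Phi(L)$ is polynomially convex.

(b) If $\Phi'$ is approximable near $\Phi(L)$, then $\Phi'\circ\Phi$ is
approximable near $L$.

(c) For any $\epsilon>0$ there is an $\alpha\in Aut(\CC^k)$ with
$\|\alpha\circ\Phi-\id\|_L<\epsilon$.
\end{lemma}

\begin{proof}
Let $\psi_n\in Aut(\CC^k)$ converge to $\Phi$ on a Runge neighborhood
of $L$. Part (a) follows from Lemma 1 and (A). For (b), compose the two
approximating sequences. For (c), take $\alpha=\psi_n^{-1}$ with $n$
large and use (B).
\end{proof}

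\section{Fatou-Bieberbach Maps With Thin Hulls}

We need the following result from [14].

\begin{theorem}[Wold]
There is an injective holomorphic map
$\omega=(\omega_1,\omega_2)\colon\CC^2\rightarrow\CC^*\times\CC$ whose
image is Runge in $\CC^*\times\CC$ but not in $\CC^2$.
\end{theorem}

Here Runge in $\CC^*\times\CC$ means that $\cO(\CC^*\times\CC)$ is
dense in $\cO(\omega(\CC^2))$. There is a compact set $Q\subset\CC^2$
such that
\begin{equation}\label{Q}
\widehat{\omega(Q)}\cap(\{0\}\times\CC)\neq\emptyset.
\end{equation}
Otherwise, by the Oka-Weil theorem, every function in
$\cO(\CC^*\times\CC)$ would be a limit of polynomials on
$\omega(\CC^2)$, and this domain would be Runge in $\CC^2$. We fix
$\omega$ and $Q$, and we write $Q_0=Q\times\{0\}\subset\CC^k$.

Let $M=\CC^*\times\CC^{k-1}$. With $\omega_i=\omega_i(z_1,z_2)$ and
$n\in\NN$ we define
\begin{align*}
\pi(z)&=(\omega_1,\ \omega_2,\ z_3,\ z_4,\dots,z_k),\\
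\theta_n(z)&=(\omega_1,\ \omega_2,\ \omega_1^{-n}z_3,\ z_4,\dots,z_k),\\
\sigma_n(w)&=(w_1,\ w_2,\ w_1^nw_3,\ w_4,\dots,w_k).
\end{align*}
The maps $\pi$ and $\theta_n$ are injective holomorphic maps from
$\CC^k$ into $M$. The polynomial map $\sigma_n$ restricts to an
automorphism of $M$, it satisfies $\sigma_n^{-1}(M)=M$, and
$$
\sigma_n\circ\theta_n=\pi.
$$
The set $\theta_n(Q_0)=\omega(Q)\times\{0\}$ does not depend on $n$,
and by \eqref{Q} its polynomial hull is not contained in $M$.

The domain $\pi(\CC^k)=\omega(\CC^2)\times\CC^{k-2}$ is pseudoconvex
and Runge in $M$. So if $K\subset\CC^k$ is compact and polynomially
convex, then $\pi(K)$ is $\cO(M)$-convex [10, Theorem 4.3.3]. Since the
ring $\mathcal R=\CC[z_1,z_1^{-1},z_2,\dots,z_k]$ is dense in $\cO(M)$,
this means that
\begin{equation}\label{laurent}
\pi(K)=\{z\in M;\ |q(z)|\leq 1\mbox{ for all }q\in\mathcal R
\mbox{ with }\|q\|_{\pi(K)}\leq 1\}.
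\end{equation}

The next lemma is the main step of the paper. The hull of $\theta_n(K)$
may be much larger than $\theta_n(K)$. The lemma shows that for large
$n$ the extra part is too thin to be used by an embedding of a given
size.

\begin{lemma}
Let $K\subset\CC^k$ be compact and polynomially convex. Let $V$ be a
Runge domain, let $E\subset V$ be compact, and let $Z\subset\CC^k$ be a
compact set with nonempty interior. Suppose that for infinitely many
$n$ we are given a Runge embedding
$$
f_n\colon V\rightarrow\widehat{\theta_n(K)}\quad\mbox{with}\quad
\theta_n(Z)\subset f_n(E).
$$
Then, along a subsequence, $\theta_n^{-1}\circ f_n\rightarrow f$ on
$V$, where $f\colon V\rightarrow K$ is a Runge embedding such that
$Z\subset f(E)$ and $Q_0\not\subset f(V)$.
\end{lemma}

\begin{proof}
Let $g_n=\sigma_n\circ f_n$. By (A) we have
$g_n(V)\subset\widehat{\pi(K)}$, so by Montel's theorem we may assume
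that $g_n\rightarrow g=(g^1,\dots,g^k)$ on $V$. Since $\pi(Z)\subset
g_n(E)$ for all $n$ and $E$ is compact, we get $\pi(Z)\subset g(E)$.
Thus $g(V)$ has an interior point, and the set
$$
V'=\{x\in V;\ g^1(x)g^3(x)\neq 0\}
$$
is dense in $V$.

We claim that $g(V)\subset\pi(K)$. Let $q\in\mathcal R$ satisfy
$\|q\|_{\pi(K)}\leq 1$, and choose $d\in\NN$ such that $z_1^dq$ is a
polynomial. Then $w_1^d\,q(\sigma_n(w))$ is a polynomial for every $n$.
So for $m\in\NN$ and $n\geq md$ the function
$$
p(w)=w_1^nw_3\,q(\sigma_n(w))^m
$$
is a polynomial. We have $p(\theta_n(z))=z_3\,q(\pi(z))^m$. Hence
$|p|\leq C$ on $\theta_n(K)$, where $C=\|z_3\|_K$, and the same bound
holds on $\widehat{\theta_n(K)}$. Let $x\in V'$. For large $n$ we have
$g_n(x)\in M$, and evaluating $p$ at $f_n(x)$ gives
$$
|g_n^3(x)|\,|q(g_n(x))|^m\leq C.
$$
Let first $n\rightarrow\infty$ and then $m\rightarrow\infty$. Since
$g^3(x)\neq 0$, we get $|q(g(x))|\leq 1$. By \eqref{laurent} this shows
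that $g(V')\subset\pi(K)$. The claim follows, since $V'$ is dense and
$\pi(K)$ is compact.

The set $\pi(\CC^k)$ is open. So on any given compact subset of $V$,
the map $g_n$ takes values in $\pi(\CC^k)$ when $n$ is large, and there
we have $f_n=\theta_n\circ\pi^{-1}\circ g_n$. Consequently
$$
\theta_n^{-1}\circ f_n\rightarrow f=\pi^{-1}\circ g\quad\mbox{on }V.
$$
We have $f(V)\subset K$ and $Z\subset f(E)$. By (B) the map $f$ is
injective, and by Lemma 1 it is a Runge embedding.

Assume finally that $Q_0\subset f(V)$. By (B) there is a compact set
$E'\subset V$ such that $\theta_n(Q_0)\subset f_n(E')$ for large $n$.
As $f_n$ is a Runge embedding, we get for large $n$ that
$$
\widehat{\theta_n(Q_0)}\subset f_n(\widehat{E'})\subset
\theta_n(\CC^k)\subset M.
$$
This contradicts \eqref{Q}.
\end{proof}

We must be able to place $Q_0$ inside any given small ball, without
disturbing a given polynomially convex set. For this we use two
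approximation theorems. Part (a) below is from [2], and part (b) is a
special case of Theorem 2.3 in [8].

\begin{theorem}[Anders\'en-Lempert, Forstneri\v c-Rosay]\

(a) A Runge embedding of a convex domain in $\CC^k$ is a locally
uniform limit of automorphisms of $\CC^k$.

(b) Let $L$ be a compact set, let $P$ be a closed ball, and let
$\phi\in Aut(\CC^k)$. Assume that $P$ and $\phi(P)$ are disjoint from
$L$, and that $L\cup P$ and $L\cup\phi(P)$ are polynomially convex.
Then there are automorphisms of $\CC^k$ converging uniformly to the
identity on $L$ and to $\phi$ on $P$.
\end{theorem}

\begin{lemma}
Let $L\subset\CC^k$ be compact and polynomially convex, and let
$Y\subset\CC^k\setminus L$ have nonempty interior. Then there is an
$\alpha\in Aut(\CC^k)$ such that $Q_0\subset\alpha(Y)$, and such that
every $\theta_n$ is approximable near $\alpha(L)$.
\end{lemma}

\begin{proof}
Let $P_0$ be a closed ball containing $Q_0$ in its interior, and pick
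$c\in\CC^2$ with $(c,0)\notin P_0$. Let $G\subset\CC^2$ be an open ball
about $c$, so small that $\omega(G)$ is convex. Each $\theta_n$ maps
the convex domain $G\times\CC^{k-2}$ biholomorphically onto the convex
domain $\omega(G)\times\CC^{k-2}$. By Theorem 4(a), it is approximable
near every polynomially convex compact subset of $G\times\CC^{k-2}$.

After applying an affine automorphism to $L$ and $Y$, we may assume
that $L$ lies in a closed ball about $(c,0)$ which is contained in
$G\times\CC^{k-2}$ and is disjoint from $P_0$. By (C) the set $L\cup
P_0$ is polynomially convex, and there is a closed ball $P\subset Y$
such that $L\cup P$ is polynomially convex. Let $\phi$ be an affine
automorphism with $\phi(P)=P_0$. By Theorem 4(b) there is an
automorphism $\alpha$ so close to the identity on $L$, and to $\phi$ on
$P$, that $\alpha(L)\subset G\times\CC^{k-2}$ and
$Q_0\subset\alpha(P)$.
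\end{proof}

\section{Barriers for Runge Embeddings}

By a \emph{test} we mean a triple $(V,E,Z)$, where $V$ is a Runge
domain, $E\subset V$ is compact, and $Z\subset\CC^k$ is a compact set
with nonempty interior.

\begin{proposition}
Let $L\subset K$ be polynomially convex compact sets in $\CC^k$, let
$U$ be an open neighborhood of $L$, and let $\epsilon>0$. Let finitely
many tests be given. Then there is an injective holomorphic map
$\Phi\colon\CC^k\rightarrow\CC^k$ that satisfies the following:

(a) $\Phi$ is approximable near $L$, and $\|\Phi-\id\|_L<\epsilon$.

(b) If $(V,E,Z)$ is one of the tests and $f\colon
V\rightarrow\widehat{\Phi(K)}$ is a Runge embedding with
$\Phi(Z)\subset f(E)$, then $f(E)\subset\Phi(U)$.
\end{proposition}

\begin{proof}
For an injective holomorphic map $\Phi\colon\CC^k\rightarrow\CC^k$ and
a test $\tau=(V,E,Z)$, let $\cF_\tau(\Phi)$ be the family of Runge
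embeddings $f\colon V\rightarrow\widehat{\Phi(K)}$ such that
$$
\Phi(Z)\subset f(E)\quad\mbox{and}\quad f(E)\not\subset\Phi(U).
$$
We want all these families to be empty. We say that $\Phi$ is
\emph{guarded} by the sets $Y_1,\dots,Y_m$ if, for each of the given
tests $\tau$, the image of every $f\in\cF_\tau(\Phi)$ contains one of
the sets $\Phi(Y_l)$. For $m=0$ this is property (b). Being guarded by
given sets is unaffected if we replace $\Phi$ by $\alpha\circ\Phi$ with
$\alpha\in Aut(\CC^k)$.

We first show that the identity is guarded by finitely many closed
balls disjoint from $L$. Each family $\cF_\tau(\id)$ is compact in the
topology of locally uniform convergence. Indeed, it is a normal family,
and a limit $f$ satisfies $f(V)\subset K$, $Z\subset f(E)$ and
$f(E)\not\subset U$. Such a limit is a Runge embedding by (B) and Lemma
1. The image of any $f\in\cF_\tau(\id)$ is open and is not contained in
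$L$, so it contains a closed ball disjoint from $L$. By (B), the same
ball lies in the image of every member of $\cF_\tau(\id)$ close to $f$.
By compactness finitely many balls suffice.

We now remove the balls one at a time. Assume that $\Phi$ is
approximable near $L$, and that it is guarded by closed balls
$Y_1,\dots,Y_m$ disjoint from $L$, where $m\geq 1$. By Lemma 2(a) the
set $\Phi(L)$ is polynomially convex. By Lemma 4 we may compose $\Phi$
with an automorphism and assume that
$$
Q_0\subset\Phi(Y_m),
$$
and that every $\theta_n$ is approximable near $\Phi(L)$. Then
$\theta_n\circ\Phi$ is approximable near $L$ by Lemma 2(b). We claim
that $\theta_n\circ\Phi$ is guarded by $Y_1,\dots,Y_{m-1}$ when $n$ is
large.

If not, there is a test $\tau=(V,E,Z)$, and for infinitely many $n$ a
map $f_n\in\cF_\tau(\theta_n\circ\Phi)$, such that
\begin{equation}\label{miss}
\theta_n(\Phi(Y_l))\not\subset f_n(V)\quad\mbox{for all }l<m.
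\end{equation}
Apply Lemma 3 with $\widehat{\Phi(K)}$ in place of $K$ and $\Phi(Z)$ in
place of $Z$. Along a subsequence we get $h_n=\theta_n^{-1}\circ
f_n\rightarrow f$, where $f\colon V\rightarrow\widehat{\Phi(K)}$ is a
Runge embedding with $\Phi(Z)\subset f(E)$ and $Q_0\not\subset f(V)$.
Since $h_n(E)\not\subset\Phi(U)$ and $\Phi(U)$ is open, we also have
$f(E)\not\subset\Phi(U)$. Hence $f\in\cF_\tau(\Phi)$, and so
$\Phi(Y_l)\subset f(V)$ for some $l\leq m$. The case $l=m$ is
impossible because $Q_0\not\subset f(V)$. If $l<m$, then by (B) the
image of $h_n$ contains $\Phi(Y_l)$ for large $n$, which contradicts
\eqref{miss}. This proves the claim.

Starting with the identity, we obtain after finitely many steps a map
that is approximable near $L$ and satisfies (b). By Lemma 2(c) we get
the estimate in (a) by composing with an automorphism.
\end{proof}

\section{Increasing Unions That Are Not $\CC^k$}

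We describe a construction that leaves some choices open. Any choices
will give Theorem 1, and special ones will give Theorem 2.

A \emph{chain} is a sequence $(V_l)$ of bounded Runge domains, indexed
by the integers $l$ from some point on, such that $\overline
V_l\subset V_{l+1}$. Let $\beta_0,\beta_1,\dots$ be the closed balls in
$\CC^k$ with rational center and radius. We will inductively construct
injective holomorphic maps $\Phi_j\colon\CC^k\rightarrow\CC^k$ for
$j\geq 0$. We write $\Phi(i,j)=\Phi_{j-1}\circ\dots\circ\Phi_i$ for
$i<j$, we let $\Phi(j,j)$ be the identity, and we put
$$
\cZ_j=\{\Phi(i,j)(\beta_m);\ 0\leq i\leq j,\ 0\leq m\leq j\}.
$$
This is a finite family of compact sets with nonempty interior, and
$\Phi_j$ maps members of $\cZ_j$ to members of $\cZ_{j+1}$.

At the beginning of step $j$ we have a connected compact set $C_j$ and
a bounded open set $W_j$ containing $\widehat{C_j}$. We start with
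$C_0=\overline B$ and $W_0=B_2$. Step $j$ consists of the following:

\medskip

(1) Choose a Runge domain $D_j\supset C_j$ whose closure is
polynomially convex and is contained in $W_j$. Choose an open set $U_j$
with $\overline D_j\subset U_j\subset W_j$.

\medskip

(2) Choose a finite collection $\cV_j$ of chains that are defined for
all $l\geq j$. We require that $\cV_{j-1}\subset\cV_j$, and that
$\cV_0$ contains the chain of balls $V_l=B_{(l+1)/(l+2)}$.

\medskip

(3) Choose a closed ball $K_j$ about the origin that contains $W_j$ and
all members of $\cZ_j$. Let $\Phi_j$ be given by Proposition 1, with
$L=\overline D_j$, $U=U_j$, $K=2K_j$, $\epsilon=2^{-j-3}$, and with the
tests
$$
(V_{j+1},\overline V_j,Z),\qquad (V_l)\in\cV_j,\quad Z\in\cZ_j.
$$

(4) Let $C_{j+1}=\Phi_j(K_j)$, and let $W_{j+1}$ be the interior of
$\widehat{\Phi_j(2K_j)}$.

\medskip

In (4), the set $\Phi_j(2K_j)$ contains all small translates of
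$C_{j+1}$, so $W_{j+1}$ does contain $\widehat{C_{j+1}}$. To find a
domain as in (1), take a smooth strictly plurisubharmonic exhaustion
function $\rho$ on $\CC^k$ which is negative on $\widehat{C_j}$,
positive outside $W_j$, and has $0$ as a regular value (see [10,
Theorem 2.6.11]). The component of $\{\rho<0\}$ that contains $C_j$ will
do.

\begin{lemma}
For each $j$ the maps $\Phi(j,l)$ converge on $\CC^k$, as
$l\rightarrow\infty$, to an injective holomorphic map $\Psi_j$. The
domains $\Omega_j=\Psi_j(\CC^k)$ increase. If $\Omega$ denotes their
union, the following hold:

(a) $\Psi_j=\Psi_{j+1}\circ\Phi_j$ and
$\|\Psi_j-\id\|_{\overline D_j}\leq 2^{-j-2}$.

(b) Every compact subset of $\Omega$ is contained in $\Psi_j(C_j)$ for
all large $j$.

(c) For every nonempty open set $O\subset\Omega$ and all large $j$
there is a $Z\in\cZ_j$ with $\Psi_j(Z)\subset O$.

(d) $\Psi_j$ restricts to a Runge embedding of $D_j$, and $\Omega$ is
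Runge.
\end{lemma}

\begin{proof}
By (3) and (4) we have $\Phi_l(\overline D_l)\subset C_{l+1}\subset
D_{l+1}$. Also, any compact set lies in some $\beta_m$, so $\Phi(j,l)$
maps it into $C_l$ for all large $l$. Since
$\|\Phi_l-\id\|_{\overline D_l}<2^{-l-3}$, the limits $\Psi_j$ exist
and satisfy (a). In particular $\Omega_j\subset\Omega_{j+1}$. We have
$\|\Psi_0-\id\|_{\overline B}\leq 1/4$, so $d\Psi_0(0)$ is invertible
by the Cauchy estimates. Hence each $\Omega_j$ has an interior point,
and each $\Psi_j$ is injective by (B).

A compact subset of $\Omega$ lies in some $\Psi_i(\beta_m)$, and a
nonempty open subset of $\Omega$ contains some $\Psi_i(\beta_m)$. For
large $j$ we have $\Psi_i(\beta_m)=\Psi_j(Z)$, where
$Z=\Phi(i,j)(\beta_m)$ belongs to $\cZ_j$ and is contained in $C_j$.
This gives (b) and (c).

By Lemma 2(a), each $\Phi_l$ restricts to a Runge embedding of $D_l$
into $D_{l+1}$. So each $\Phi(j,l)$ restricts to a Runge embedding of
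$D_j$, and by Lemma 1 so does $\Psi_j$. By (b), every compact subset of
$\Omega$ lies in one of the Runge domains $\Psi_j(D_j)$. Hence $\Omega$
is Runge.
\end{proof}

\begin{lemma}
Let $(V_l)\in\cV_j$ and $V=\cup_lV_l$. Let $F\colon V\rightarrow\Omega$
be a Runge embedding whose image is relatively compact in $\Omega$. If
$\Psi_j(Z)\subset F(\overline V_j)$ for some $Z\in\cZ_j$, then
$F(\overline V_j)\subset\Psi_j(U_j)$.
\end{lemma}

\begin{proof}
We prove that
\begin{equation}\label{descent}
F(\overline V_l)\subset\Psi_l(U_l)
\end{equation}
for all $l\geq j$, by downward induction. For large $l$ it holds by
Lemma 5(b). Let $l\geq j$ and assume that it holds for $l+1$. By Lemma
1, the map $f=\Psi_{l+1}^{-1}\circ F$ is a Runge embedding of
$V_{l+1}$ into
$$
U_{l+1}\subset W_{l+1}\subset\widehat{\Phi_l(2K_l)}.
$$
The set $Z'=\Phi(j,l)(Z)$ belongs to $\cZ_l$, and
$$
\Phi_l(Z')=\Psi_{l+1}^{-1}(\Psi_j(Z))\subset f(\overline V_j)\subset
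f(\overline V_l).
$$
The triple $(V_{l+1},\overline V_l,Z')$ is one of the tests used in
step $l$, so $f(\overline V_l)\subset\Phi_l(U_l)$. Applying
$\Psi_{l+1}$ gives \eqref{descent}.
\end{proof}

\emph{Proof of Theorem 1:} Carry out the construction with any choices
in (1), (2) and (3). Property (i) is contained in Lemma 5(d).

To prove (ii), let $Z$ and $r$ be given, and fix $r<s<1$. Choose $j$ so
large that $r/s\leq(j+1)/(j+2)$, and such that $\Psi_j$ maps some
member of $\cZ_j$ into $Z$. This is possible by Lemma 5(c). Let
$F\colon B\rightarrow\Omega$ be a Runge embedding with $Z\subset
F(B_r)$. Then $z\mapsto F(sz)$ is a Runge embedding of $B$ with
relatively compact image in $\Omega$. Lemma 6, applied to this map and
the chain of balls, gives $F(B_r)\subset\Psi_j(U_j)$. So (ii) holds
with $A=\Psi_j(K_j)$.

To prove (iii), assume that $F\colon\CC^k\rightarrow\Omega$ is a Runge
embedding. Apply (ii) with $Z=F(\overline B)$ and $r=1/2$ to the Runge
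embeddings $z\mapsto F(Rz)$ of $B$, where $R>2$. We get
$F(B_{R/2})\subset A$ for all such $R$, which contradicts Liouville's
theorem. Since $\Omega$ is itself Runge, it is not biholomorphic to
$\CC^k$. In particular $\Omega\neq\CC^k$, so the $\Omega_j$ are
Fatou-Bieberbach domains. \ $\square$

\section{Rigid Unions}

In [4] the rigidity of generic strongly pseudoconvex domains is
transferred to non-Stein long $\CC^k$'s by means of a core that every
biholomorphism must preserve. Here we show instead that a
biholomorphism must almost preserve the domains $D_j$ for all large
$j$. We need the following result from [5].

\begin{theorem}[Burns-Shnider-Wells]
Let $D\subset\CC^k$ be a bounded strongly pseudoconvex domain with
smooth boundary. Every $C^2$-neighborhood of $D$ contains infinitely
many smoothly bounded domains that are pairwise non-biholomorphic and
have no automorphism other than the identity.
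\end{theorem}

\begin{lemma}
Let $D,D'\subset\CC^k$ be bounded domains with smooth boundary, let
$C\subset D$ and $C'\subset D'$ be compact, and let $\delta>0$. Then
there are compact sets $E,E'$ and open sets $U,U'$ with
$$
C\subset E\subset D,\quad C'\subset E'\subset D',\quad
\overline D\subset U,\quad\overline{D'}\subset U',
$$
such that the following holds. Let $f$ be a biholomorphic map from a
neighborhood of $E$ onto a neighborhood of $E'$, and assume that
$$
f(E)\subset U',\qquad f^{-1}(E')\subset U,\qquad f(C)\cap
C'\neq\emptyset.
$$
Then there is a biholomorphic map $\varphi\colon D\rightarrow D'$ with
$\|f-\varphi\|_C<\delta$.
\end{lemma}

\begin{proof}
Suppose not. Let $E_n,E_n'$ exhaust $D,D'$, let $U_n,U_n'$ be bounded
neighborhoods shrinking to $\overline D,\overline{D'}$, and let $f_n$
be corresponding maps for which the conclusion fails. Choose $p_n\in C$
with $f_n(p_n)\in C'$. Passing to a subsequence we have
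$p_n\rightarrow p$, $f_n\rightarrow\varphi$ on $D$ and
$f_n^{-1}\rightarrow\psi$ on $D'$, where
$\varphi(D)\subset\overline{D'}$ and $\psi(D')\subset\overline D$.

Since $\varphi(p)\in C'\subset D'$, we have $\psi\circ\varphi=\id$ near
$p$. By (B) both $\varphi$ and $\psi$ are injective, hence open. As
each of the two domains is the interior of its closure, we get
$\varphi(D)\subset D'$ and $\psi(D')\subset D$. Passing to the limit
now shows that $\varphi$ and $\psi$ are inverse to each other. So the
conclusion holds for $f_n$ when $n$ is large, a contradiction.
\end{proof}

The conclusion of Lemma 7 remains true if $E,E'$ are enlarged and
$U,U'$ are made smaller.

\medskip

\emph{Proof of Theorem 2:} We carry out the construction of Section 6
for all $a\in\{0,1\}^\NN$ simultaneously, and we mark the objects with
a superscript $a$. The choices made in step $j$ will depend only on the
first $j$ digits of $a$, so step $j$ involves $2^j$ sets of choices.

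In (1), we start from the strongly pseudoconvex domain described in
Section 6. Its small $C^2$-perturbations also meet the requirements,
since they are defined by strictly plurisubharmonic exhaustion
functions close to $\rho$. Using Theorem 5, we choose the $2^j$ domains
$D^a_j$ one after the other, so that they are pairwise
non-biholomorphic and have no automorphism other than the identity.

Next we apply Lemma 7, with $\delta=2^{-j}$, to each of the finitely
many choices
$$
(D,C)=(D^a_j,C^a_j),\qquad(D',C')=(D^b_j,C^b_j),
$$
including those with $a=b$. We get compact sets $E^a_j\subset D^a_j$
and neighborhoods $U^a_j\subset W^a_j$ of $\overline{D^a_j}$ that work
for all these choices. This completes (1).

In (2), we choose for each of the $2^j$ domains $D^a_j$ a chain
$(V_l)_{l\geq j}$ with union $D^a_j$ and with $E^a_j\subset V_j$. We
add all these chains to the collection $\cV_j$, which is the same for
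all $a$. Parts (3) and (4) are as before. The resulting domains
$\Omega^a$ have all the properties in Theorem 1.

Let $F\colon\Omega^a\rightarrow\Omega^b$ be biholomorphic. Since both
domains are Runge, $F$ and $F^{-1}$ are Runge embeddings. Define
$$
f_j=(\Psi^b_j)^{-1}\circ F\circ\Psi^a_j
$$
on the open set where this makes sense. It is a biholomorphic map onto
an open set.

By Lemma 5(d), $F\circ\Psi^a_j$ is a Runge embedding of $D^a_j$, and
its image is relatively compact in $\Omega^b$. The set
$\Psi^b_0(\beta_0)$ is the image under $\Psi^b_j$ of a member of
$\cZ^b_j$. By Lemma 5(b) it is contained in $F(\Psi^a_j(C^a_j))$ when
$j$ is large. So for large $j$ we may apply Lemma 6 in $\Omega^b$, with
the chain that exhausts $D^a_j$. We get
$$
F(\Psi^a_j(E^a_j))\subset\Psi^b_j(U^b_j).
$$
Thus $f_j$ is defined near $E^a_j$, and $f_j(E^a_j)\subset U^b_j$. The
same argument applied to $F^{-1}$ shows that $f_j^{-1}$ is defined near
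$E^b_j$, and that $f_j^{-1}(E^b_j)\subset U^a_j$.

Fix $z\in\Omega^a$. By Lemma 5(b), for large $j$ we can write
$z=\Psi^a_j(z_j)$ and $F(z)=\Psi^b_j(w_j)$ with $z_j\in C^a_j$ and
$w_j\in C^b_j$. Then $f_j(z_j)=w_j$, so $f_j$ satisfies all the
hypotheses of Lemma 7. Hence there is a biholomorphic map
$\varphi_j\colon D^a_j\rightarrow D^b_j$ with
$\|w_j-\varphi_j(z_j)\|<2^{-j}$. By the choice of the domains, the
first $j$ digits of $a$ and $b$ agree, and $\varphi_j$ is the identity.
This holds for all large $j$, so $a=b$. Finally, Lemma 5(a) gives
$$
\|F(z)-z\|\leq\|\Psi^b_j(w_j)-w_j\|+\|w_j-z_j\|+\|z_j-\Psi^a_j(z_j)\|
<2^{1-j}
$$
for all large $j$. So $F(z)=z$. \ $\square$

\vskip 3pc

\centerline{\bf Bibliography}

\vskip 1pc

[1] S. An, Y.-H. Du, B. Guo, P.-C. Wang, S.-Y. Xie: \emph{Oka Manifolds
Are Ubiquitous}, arXiv:2610.10493, 2026.

[2] E. Anders\'en, L. Lempert: \emph{On the Group of Holomorphic
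Automorphisms of $\CC^n$}, Invent. Math. 110, 371-388, 1992.

[3] S. Bera, K. Verma: \emph{Uniform Non-Autonomous Basins of
Attraction}, Invent. Math. 238, 2024.

[4] L. Boc Thaler, F. Forstneri\v c: \emph{A Long $\CC^2$ Without
Holomorphic Functions}, Anal. PDE 9, 2031-2050, 2016.

[5] D. Burns, S. Shnider, R. O. Wells: \emph{Deformations of Strictly
Pseudoconvex Domains}, Invent. Math. 46, 237-253, 1978.

[6] J. E. Forn\ae ss, N. Sibony: \emph{Some Open Problems in Higher
Dimensional Complex Analysis and Complex Dynamics}, Publ. Mat. 45,
529-547, 2001.

[7] F. Forstneri\v c, F. Kutzschebauch: \emph{The First Thirty Years of
Anders\'en-Lempert Theory}, Anal. Math. 48, 489-544, 2022.

[8] F. Forstneri\v c, J.-P. Rosay: \emph{Approximation of Biholomorphic
Mappings by Automorphisms of $\CC^n$}, Invent. Math. 112, 323-349,
1993. Erratum, Invent. Math. 118, 573-574, 1994.

[9] S. Gorai: \emph{A New Class of Smooth Algebraic Varieties With the
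Density Property and a Counterexample to the T\'oth-Varolin
Conjecture}, arXiv:2610.27660, 2026.

[10] L. H\"ormander: \emph{An Introduction to Complex Analysis in
Several Variables}, 3rd ed., North-Holland, Amsterdam, 1990.

[11] J.-P. Rosay, W. Rudin: \emph{Holomorphic Maps from $\CC^n$ to
$\CC^n$}, Trans. Amer. Math. Soc. 310, 47-86, 1988.

[12] E. L. Stout: \emph{Polynomial Convexity}, Birkh\"auser, Boston,
2007.

[13] E. F. Wold: \emph{Fatou-Bieberbach Domains}, Internat. J. Math.
16, 1119-1130, 2005.

[14] E. F. Wold: \emph{A Fatou-Bieberbach Domain in $\CC^2$ Which Is
Not Runge}, Math. Ann. 340, 775-780, 2008.

[15] E. F. Wold: \emph{A Long $\CC^2$ Which Is Not Stein}, Ark. Mat. 48,
207-210, 2010.

\end{document}
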